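# Polynomial independence fools polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $(d/\varepsilon)^{O(1)}$-wise independent distribution on $\{\pm1\}^n$ fools every degree-$d$ polynomial threshold function with error $\varepsilon$. The bound does not depend on $n$ or on the coefficients. The best previous bound was doubly exponential in $d$. As a consequence, Boolean polynomial threshold functions have a pseudorandom generator with seed length $(d/\varepsilon)^{O(1)}\log n$. For Gaussian inputs, $O(d^5\varepsilon^{-2}\log^3(d/\varepsilon))$-wise independence suffices, which is optimal in $\varepsilon$ up to logarithmic factors.

## 1. Introduction

A degree-$d$ polynomial threshold function (PTF) is the indicator of $\{p\ge0\}$ for a real polynomial $p$ of degree at most $d$. The asymptotic Gotsman–Linial conjecture says that its average sensitivity on the cube is $O(d\sqrt n)$. Moore and Russell [MR] proved this on average over rotations of $p$, and a proof for all PTFs was released in 2026 [OAI].

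The sensitivity bound implies that a PTF is close on average to a polynomial of degree $\mathrm{poly}(d/\varepsilon)$. That is enough for learning. Derandomization by bounded independence needs more: approximating polynomials that lie above and below the PTF at every point. This paper shows that they exist.

Let $\nu$ be the uniform distribution on $\{\pm1\}^n$. A distribution $\mu$ is *$k$-wise independent* if every set of at most $k$ coordinates is uniform. It *$\varepsilon$-fools* $f$ if $|\mathbb E_\mu f-\mathbb E_\nu f|\le\varepsilon$.

### Previous results

Diakonikolas, Gopalan, Jaiswal, Servedio and Viola [DGJSV] proved that $k=\tilde O(\varepsilon^{-2})$ fools halfspaces, and asked about higher degrees. Diakonikolas, Kane and Nelson [DKN] obtained $\tilde O(\varepsilon^{-9})$ for $d=2$. For general $d$, the best bound we know of, for bits or for Gaussians, is Kane's $k=O_d(1)\,\varepsilon^{-2^{O(d)}}$ [K1]. Kane observed that $\Omega(d^2/\varepsilon^2)$ is necessary, and asked whether even $O_d(\varepsilon^{-\mathrm{poly}(d)})$ could be proved. The Gaussian question appears in O'Donnell's list of open problems [O2].

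Specially designed generators on the cube achieve seed length $2^{O(d)}\varepsilon^{-8d-3}\log n$ (Meka and Zuckerman [MZ]) and $O_{d,c}(\varepsilon^{-11-c}\log n)$ (Kane [K2]). See [KL] for very small error. None of these is nontrivial for $d\ge\log n$. Seed length polynomial in $d$ was known for Gaussian inputs [OST, KM]. It was also obtained recently for two different classes, polynomials over $\mathbb F_2$ and Boolean-valued polynomials [ECB].

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $n,d\ge1$ and $0<\varepsilon\le1/4$, and let $p$ be a real polynomial of degree at most $d$. If $\mu$ is $k$-wise independent on $\{\pm1\}^n$ and $k\ge(d/\varepsilon)^C$, then
$$|\mu(p\ge0)-\nu(p\ge0)|\le\varepsilon .$$

**Theorem 2.** Let $p,d,\varepsilon$ be as above, and let $G$ be a standard Gaussian vector in $\mathbb R^n$. Suppose that any $k$ or fewer coordinates of $X$ are independent standard Gaussians, where $k\ge Cd^5\varepsilon^{-2}\log^3(d/\varepsilon)$. Then $|\Pr[p(X)\ge0]-\Pr[p(G)\ge0]|\le\varepsilon$.

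**Corollary 3.**

1. Degree-$d$ PTFs on the cube have an explicit pseudorandom generator with error $\varepsilon$ and seed length $(d/\varepsilon)^{O(1)}\log n$.
2. Each such PTF $f$ has polynomials $f_-\le f\le f_+$ of degree $(d/\varepsilon)^{O(1)}$ with $\mathbb E_\nu(f_+-f_-)\le\varepsilon$.
3. Consider a linear threshold gate with arbitrary weights, applied to $\mathsf{AC}^0$ circuits of depth $h$ and total size $S$. It is $\varepsilon$-fooled by $(\log(S/\varepsilon))^{O(h)}\varepsilon^{-O(1)}$-wise independence.

For constant error, the generator is nontrivial up to degree $n^{\Omega(1)}$, and part 3 extends Braverman's theorem [Br] to circuits with a threshold gate on top. Our exponent $C$ is large. Whether $O(d^2/\varepsilon^2)$ suffices remains open.

### Outline and credit

Section 3 proves a version of Theorem 1 in which $k$ also depends on the logarithm of the norm of $p$. This already gives Theorem 2. On the cube, however, the values of $p$ can span arbitrarily many orders of magnitude.

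Section 4 shows that the order of magnitude of $p$ is usually constant on small random subcubes. Sections 5 and 6 use this to replace $p$, at each scale, by a ratio of polynomials of norm at most one. The replacement is valid under every $k$-wise independent distribution. Section 7 combines the scales.

Section 3 compares the dimensions of spaces of polynomials before and after multiplication by $p$. This idea goes back to [Sm, ABFR], and it underlies the recent influence bounds in [Gr, OAI]. Multiplying by a truncated cutoff is in the spirit of [Ra, Br]. Lemma 10 is a relative of the restriction lemmas in [KKL, OST], and Lemma 11 is a variant of the regularity lemma in [DSTW]. We do not use the Gotsman–Linial bound.

## 2. Preliminaries

The constants $C,c>0$, and those implicit in $O(\cdot)$ and $\mathrm{poly}(\cdot)$, are absolute. When a proof gives error $O(\beta)$ in place of $\beta$, we tacitly rescale $\beta$.

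Norms are taken under $\nu$. For a subcube $F$, we write $\|f\|_{a,F}$ for the $L^a$ norm under the uniform distribution on $F$. We write $f^{\le j}$ and $f^{>j}$ for Fourier truncations, and $\mathrm{Inf}_i f=\sum_{S\ni i}\hat f(S)^2$. A *$\lambda$-random* subset contains each element independently with probability $\lambda$.

Let $x^\omega$ be $x$ with the coordinates in $\omega\subseteq[n]$ negated. If $x$ is $k$-wise independent, then so is $x^\omega$ for any $\omega$ independent of $x$. A $k$-wise independent distribution agrees with $\nu$ on polynomials of degree at most $k$.

We use three standard results.

**Hypercontractivity** [O1, Ch. 9]. For $a\ge2$ and real or complex $f$,
$$\|f\|_a^2\le\sum_S(a-1)^{|S|}|\hat f(S)|^2. \tag{1}$$
By Hölder's inequality, polynomials $Q_i$ of degree at most $\ell$ therefore satisfy
$$\|Q_1\cdots Q_a\|_2\le(2a)^{a\ell/2}\prod_i\|Q_i\|_2. \tag{2}$$

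**Small-set expansion** [O1, Ch. 9]. If $x$ is uniform and $y$ is obtained by resampling a $\lambda$-random set of its coordinates, then
$$\Pr[x\in A,\ y\in A]\le\nu(A)^{2/(2-\lambda)}. \tag{3}$$

**Anticoncentration.** If $\deg q\le\ell$ and $\mathbb E q(G)^2\ge1$, then $\Pr[|q(G)|\le\theta]\le C\ell\theta^{1/\ell}$ [CW]. Combining this with the invariance principle [MOO, Theorem 2.1] gives the following. If $q$ is multilinear of degree at most $\ell$, with variance $1$ and all influences at most $\tau$, then
$$\nu(|q|\le\theta)\le C\ell\,(\theta^{1/\ell}+\tau^{1/(8\ell)}). \tag{4}$$

## 3. Polynomials of bounded norm

Call $F:\{\pm1\}^n\to\mathbb C$ *$\sigma$-smooth* if $\|F^{>j}\|_2^2\le2e^{-\sigma^2j/2}$ for all $j\ge0$.

We construct smooth functions by adding dummy variables. Fix $\ell\ge1$ and $0<\sigma\le1/(4\ell)$. For $N>n$, let $\mathcal P_j$ be the space of polynomials of degree at most $j$ on $\{\pm1\}^N$. Put
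$$r=\lfloor(1-\sigma)N/2\rfloor,\qquad D=\dim\mathcal P_r .$$
Let $[f]$ denote $1/D$ times the average of $f$ over the last $N-n$ variables.

**Lemma 4.** For all sufficiently large $N$, the following hold.

(a) $\dim\mathcal P_{r+\ell}\le2D$ and $\dim\mathcal P_{r-\ell}\ge(1-3\sigma\ell)D$.

(b) If $\phi_i\in\mathcal P_j$ are orthonormal, then $\sum_i|\phi_i(x)|^2\le\dim\mathcal P_j$ for every $x$.

(c) If $\phi_i\in\mathcal P_r$ are orthonormal and $f_i\in\mathcal P_r$ satisfy $\|f_i\|_2\le1$, then $F=[\sum_if_i\overline{\phi_i}]$ is $\sigma$-smooth.

*Proof.* Let $\varrho=(1-\sigma)/(1+\sigma)$. Comparing consecutive binomial coefficients shows that, for each fixed integer $a$ and for $N'\in\{N,N-n\}$,
$$\binom{N'}{\le r-a}\Big/\binom{N'}{\le r}\longrightarrow\varrho^{a}\qquad(N\to\infty).$$
Since $\varrho^{-\ell}\le e^{2/3}<2$ and $\varrho^\ell\ge1-2\sigma\ell$, this proves (a).

Part (b) is Bessel's inequality, because evaluation at $x$ has squared norm $\dim\mathcal P_j$ on $\mathcal P_j$.

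For (c), fix $S\subseteq[n]$. Among the sets $T\subseteq[N]$ with $|T|\le r$, let $\pi(S)$ be the fraction that also satisfy $|T\triangle S|\le r$. Splitting according to $B=T\cap[n]$, and bounding a maximum below by an average, gives
$$\lim_{N\to\infty}\pi(S)=\frac{\sum_{B\subseteq[n]}\varrho^{\max(|B|,|B\triangle S|)}}{(1+\varrho)^n}\le\Big(\frac{2\sqrt\varrho}{1+\varrho}\Big)^{|S|}=(1-\sigma^2)^{|S|/2}.$$
Thus, for large $N$, we have $\pi(S)\le2e^{-\sigma^2|S|/2}$ for all $S\subseteq[n]$.

Put $A_{T,T'}=\sum_i\hat f_i(T)\overline{\hat\phi_i(T')}$. Orthonormality gives $\sum|A_{T,T'}|^2=\sum_i\|f_i\|_2^2\le D$. Also $\hat F(S)=D^{-1}\sum_TA_{T,T\triangle S}$, and this sum has at most $\pi(S)D$ nonzero terms. By Cauchy–Schwarz,
$$|\hat F(S)|^2\le\frac{\pi(S)}D\sum_T|A_{T,T\triangle S}|^2 .$$
Sum over $|S|>j$. ∎

**Lemma 5.** Let $F$ be $\sigma$-smooth with $\sigma\le1/4$, and let $\deg Q\le\ell$. If $j\ge C\sigma^{-2}\ell\ln(\ell/\sigma)$, then $\|QF^{>j}\|_2\le e^{-\sigma^2j/8}\|Q\|_2$.

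*Proof.* Let $F_i$ be the degree-$i$ part of $F$, where $i\ge1$. Hölder's inequality and (1) give
$$\|QF_i\|_2\le\|Q\|_{2+2i}\|F_i\|_{2+2/i}\le(3i)^{\ell/2}\|Q\|_2\cdot e\sqrt2\,e^{-\sigma^2(i-1)/4}.$$
For $i>j$ we have $(3i)^{\ell/2}\le e^{\sigma^2i/16}$. Summing over $i>j$ gives $O(\sigma^{-2})e^{-3\sigma^2j/16}\|Q\|_2$, which is enough. ∎

**Lemma 6 (smooth cutoff).** For every real $Q$ of degree at most $\ell$, there is a $\frac1{4\ell}$-smooth function $\chi:\{\pm1\}^n\to[0,1]$ with
$$\mathbb E_\nu[\chi Q^2]\le2,\qquad \mathbb E_\nu[1-\chi]\le4\,\nu(|Q|>1).$$

*Proof.* Take $\sigma=1/(4\ell)$. Choose a real orthonormal basis $\phi_1,\dots,\phi_D$ of $\mathcal P_r$ that diagonalizes the form $\|Qf\|_2^2$, so that the functions $Q\phi_i$ are orthogonal. Call $i$ *large* if $\|Q\phi_i\|_2^2>2$, and set
$$\chi=\Big[\sum_{i\text{ not large}}\phi_i^2\Big].$$
By Lemma 4, $\chi$ is smooth and takes values in $[0,1]$. The first inequality is immediate.

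For large $i$, the functions $\psi_i=Q\phi_i/\|Q\phi_i\|_2$ are orthonormal in $\mathcal P_{r+\ell}$. Each satisfies $\mathbb E[\psi_i^2\mathbf 1_{|Q|\le1}]\le1/2$. By Lemma 4(a,b),
$$\tfrac12\#\{\text{large }i\}\le\mathbb E\Big[\mathbf 1_{|Q|>1}\sum_i\psi_i^2\Big]\le2D\,\nu(|Q|>1).$$
Finally, $\mathbb E[1-\chi]=\#\{\text{large }i\}/D$. ∎

**Proposition 7 (rare events stay rare).** Let $Q$ be real, with degree at most $\ell$ and $\|Q\|_2\le e^m$, where $m\ge1$. Let $0<\eta\le1$. For some $k=\mathrm{poly}(\ell,m,1/\eta)$, every $k$-wise independent $\mu$ satisfies
$$\mu(|Q|>1+\eta)\le16\,\nu(|Q|>1)+e^{-m}.$$

*Proof.* Choose an integer $a=O(m/\eta)$ such that $K=(1+\eta)^a$ satisfies $24/K^2\le e^{-m}$. Let $R=Q^a$, and let $\chi$ be the cutoff for $R$ from Lemma 6. By (2) and Lemma 5, there is $j=\mathrm{poly}(\ell,m,1/\eta)$ with $\|R\chi^{>j}\|_2\le1$. Then $b=\chi^{\le j}$ satisfies
$$\|bR\|_2\le\sqrt2+1,\qquad\|1-b\|_2^2\le\|1-\chi\|_2^2\le4\nu(|Q|>1).$$
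Considering the cases $b\le1/2$ and $b>1/2$ gives the pointwise bound
$$\mathbf 1_{|R|>K}\le4(1-b)^2+4b^2R^2/K^2 .$$
The right side has degree at most $2j+2a\ell$, so its expectation under $\mu$ equals its expectation under $\nu$. ∎

**Proposition 8 (thresholds with a margin).** Let $p$ be real, with degree at most $d$ and $\|p\|_2\le W$, where $W\ge1$. Let $0<\varepsilon\le1/4$ and $L=\ln(W/\varepsilon)$. If $\mu$ is $k$-wise independent with
$$k\ge Cd^2\varepsilon^{-2}L^2\big(L+d\ln(dL/\varepsilon)\big),$$
then $\mu(p>0)\ge\nu(p\ge1)-\varepsilon$.

*Proof.* Let $q=p-1/2$. Fix $s\in[\varepsilon,W/\varepsilon]$ and put $z=q/s+\mathrm i$. Then $|z|\ge1$ everywhere and $\|z\|_2\le3W/\varepsilon$. We first show that $\mu$ fools $1/z$.

Apply Lemma 4 with $\ell=d$ and $\sigma=\varepsilon/(dL)$. Let $\phi_i=zf_i$ be an orthonormal basis of $z\mathcal P_{r-d}\subseteq\mathcal P_r$. Since $\|f_i\|_2\le1$, the function $F=[\sum f_i\overline{\phi_i}]$ is $\sigma$-smooth. Moreover, $zF=[\sum|\phi_i|^2]$ takes values in $[0,1]$ and has mean at least $1-3\varepsilon/L$. Hence $\|1-zF\|_2^2\le3\varepsilon/L$.

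By Lemma 5, the truncation $b=F^{\le\lfloor k/2\rfloor-d}$ satisfies $\|1-zb\|_2^2=O(\varepsilon/L)$. At every point,
$$\Big|\frac1z-(2b-zb^2)\Big|=\frac{|1-zb|^2}{|z|}\le|1-zb|^2 .$$
Both $2b-zb^2$ and $|1-zb|^2$ have degree at most $k$. Therefore $|\mathbb E_\mu z^{-1}-\mathbb E_\nu z^{-1}|=O(\varepsilon/L)$.

Now use the identity
$$\arctan\frac q\varepsilon=\arctan\frac{\varepsilon q}W+\int_\varepsilon^{W/\varepsilon}\operatorname{Re}\frac1{q/s+\mathrm i}\,\frac{ds}s .$$
The first term on the right has expected absolute value $O(\varepsilon)$ under both distributions. The measure $ds/s$ has total mass at most $2L$. So $\mu$ fools $\psi=\frac12+\frac1\pi\arctan(q/\varepsilon)$ with error $O(\varepsilon)$. The result follows from $\mathbf 1_{p\ge1}-\varepsilon\le\psi\le\mathbf 1_{p>0}+\varepsilon$. ∎

**Proof of Theorem 2.** Assume $p\neq0$, and normalize so that $\mathbb Ep(G)^2=1$. For $\theta=(c\varepsilon/d)^d$, the Carbery–Wright inequality gives $\Pr[|p(G)|\le2\theta]\le\varepsilon$.

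Apply the monotone quantile map to each $X_i$ to obtain a variable $Y_i$ distributed as $M^{-1/2}$ times a sum of $M$ independent signs. Then $Y\to X$ almost surely as $M\to\infty$. Given $Y$, choose independently for each $i$ a uniform block of $M$ signs with normalized sum $Y_i$. The resulting $nM$ signs are $k$-wise independent.

As a polynomial in these signs, $p(Y)/\theta-1$ has norm at most $3/\theta$ for large $M$. Apply Proposition 8 with $L=O(d\log(d/\varepsilon))$, and let $M\to\infty$. By the central limit theorem,
$$\Pr[p(X)\ge\theta]\ge\Pr[p(G)>2\theta]-\varepsilon\ge\Pr[p(G)\ge0]-2\varepsilon .$$
Apply the same argument to $-p$. ∎

## 4. The order of magnitude of a polynomial is locally constant

From now on, $p$ has degree at most $d$ and no zeros on the cube. This loses no generality in Theorem 1, since we may add a small positive constant to $p$.

**Lemma 9.** Let $M\ge2d$ be even, and let $q$ be a nowhere-zero polynomial of degree at most $d$ on $\{\pm1\}^M$. A uniformly random edge $(x,y)$ satisfies
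$$\Pr\Big[\big|\ln|q(x)|-\ln|q(y)|\big|>M^{3/2}\Big]=O(d/\sqrt M).$$

*Proof.* In this proof, vectors indexed by the cube carry the unnormalized inner product, and functions also act as diagonal matrices. Put $L=M^{3/2}$ and $g=\ln q^2$.

Let $X$ be the $2^M\times D$ sign matrix whose columns are the monomials of degree at most $M/2-d$. For a real function $h$ on the cube, define
$$\Phi(h)=\ln\det(X^{\mathsf T}e^hX)=\ln\sum_B\det(X_B)^2\exp\Big(\sum_{x\in B}h(x)\Big).$$
The second expression is the Cauchy–Binet formula, with $B$ ranging over sets of $D$ independent rows. It shows that $\Phi$ is convex. The numbers $\det(X_B)^2$ are positive integers with sum $2^{MD}$. Hence
$$\Psi(h)\le\Phi(h)\le\Psi(h)+MD,\qquad\text{where }\Psi(h)=\max_B\sum_{x\in B}h(x).$$

Take $w=1+\frac12\sin(\xi g+\zeta)$ with $0\le\xi\le1/L$, and let $h=\ln w$. Both $g+Lh$ and $g-Lh$ are nondecreasing functions of $g$. A basis of rows chosen greedily in decreasing order of $g$ therefore attains $\Psi$ for all three of $g$ and $g\pm Lh$. It follows that $\Psi(g+Lh)+\Psi(g-Lh)=2\Psi(g)$. By convexity,
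$$\Phi(g+h)-\Phi(g)-\nabla\Phi(g)\cdot h\le\frac{\Phi(g+Lh)+\Phi(g-Lh)-2\Phi(g)}L\le\frac{2D}{\sqrt M}. \tag{5}$$

Let $\Pi$ be the orthogonal projection onto the column space of $qX$. Choose an orthonormal basis $\phi_i$ of this space that diagonalizes $\Pi w\Pi$. Write $\mathbb E_i$ for expectation under the probability vector $\phi_i^2$. The left side of (5) equals $\sum_i(\ln\mathbb E_iw-\mathbb E_i\ln w)$. The second derivative of $\ln$ is at most $-4/9$ on $[1/2,3/2]$, so this sum is at least
$$\tfrac29\sum_i\mathrm{Var}_i(w)=\tfrac29\big(\operatorname{tr}(\Pi w^2)-\operatorname{tr}(\Pi w\Pi w)\big)=\tfrac19\sum_{x,y}\Pi_{xy}^2(w(x)-w(y))^2 .$$

Let $P$ be the projection onto polynomials of degree at most $M/2$. Its range contains that of $\Pi$. Thus $P-\Pi$ is a projection, and
$$\sum_{x,y}(P-\Pi)_{xy}^2=\operatorname{rank}(P-\Pi)\le d\binom M{M/2}\le\frac{d2^M}{\sqrt M}.$$
Since $|w(x)-w(y)|\le1$, we conclude that
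$$\sum_{x,y}P_{xy}^2(w(x)-w(y))^2=O(d2^M/\sqrt M).$$

On each of the $M2^M$ ordered edges, $P_{xy}=2^{-M}\binom{M-1}{M/2}\ge c/\sqrt M$. So the average of $(w(x)-w(y))^2$ over edges is $O(d/\sqrt M)$.

Finally, average over uniform $\zeta\in[0,2\pi]$ and $\xi\in[0,1/L]$. With $s=(g(x)-g(y))/L$, the average of $(w(x)-w(y))^2$ is $\frac14(1-\frac{\sin s}s)$. This is at least $1/8$ when $|s|\ge2$. ∎

For $J\subseteq[n]$, let $N_J(x)$ be the $L^2$ norm of $p$ on the subcube through $x$ with free coordinates $J$.

**Lemma 10.** Let $0<\beta\le1/2$ and $0\le\lambda\le c\beta^3/d^5$. If $x$ is uniform and $J$ is an independent $\lambda$-random set, then
$$\Pr\big[N_J(x)>e^{C(d/\beta)^3}|p(x)|\big]\le\beta .$$

*Proof.* Let $M$ be the least even integer that is at least $(d/\beta)^2$, and put $L=M^{3/2}$. Let $y$ be uniform and let $J_0$ be $(2/M)$-random. Obtain $x$ from $y$ by resampling the coordinates in $J_0$.

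Choose a uniform $z\in\{\pm1\}^n$ and a uniform map $\kappa:[n]\to[M]$. The map $s\mapsto(z_is_{\kappa(i)})_i$ sends a random edge of $\{\pm1\}^M$ to a pair distributed as $(x,y)$. Lemma 9 therefore gives
$$\Pr\big[\,|\ln|p(x)|-\ln|p(y)||>L\,\big]=O(\beta). \tag{6}$$

Condition on $(J_0,y)$. On the subcube they determine, apply Lemma 6 to $Q=p/(e^L|p(y)|)$, and put $f=1-\chi$. By (6), the mean of $\|f\|_2^2$ over $(J_0,y)$ is $O(\beta)$.

Let $J$ be a $\lambda'$-random subset of $J_0$, where $\lambda'=\lambda M/2\le c\beta/d^3$. Then $(J,x)$ has the required distribution. Let $F$ be the subcube through $x$ with free coordinates $J$, and put $a=2d+1$. Apply (1) on $F$ and average over $(J,x)$, keeping $(J_0,y)$ fixed:
$$\mathbb E\|f\|_{a,F}^2\le\sum_Se^{a\lambda'|S|}\hat f(S)^2=\|f\|_2^2+(e^{a\lambda'}-1)\sum_{j\ge0}e^{a\lambda'j}\|f^{>j}\|_2^2 .$$
Here $\|f^{>j}\|_2^2\le2e^{-j/(32d^2)}$ and $a\lambda'\le1/(64d^2)$. So the last term is $O(a\lambda'd^2)=O(\beta)$.

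By Markov's inequality, outside an event of probability $O(\beta)$ we have $\|f\|_{a,F}\le1/6$ and $\mathbb E_F[\chi Q^2]\le1/\beta$. In that case Hölder's inequality and (1) give
$$\mathbb E_F[fQ^2]\le\|f\|_{a,F}\|Q\|_{2+1/d,F}^2\le\tfrac e6\,\mathbb E_FQ^2 .$$
Since $\chi+f=1$, it follows that $\mathbb E_FQ^2\le2/\beta$. Together with (6), this gives $N_J(x)\le\sqrt{2/\beta}\,e^{2L}|p(x)|$ with probability $1-O(\beta)$. ∎

**Lemma 11.** Let $\deg q\le\ell$ and $0<\beta\le1/2$. For some $L=\mathrm{poly}(\ell/\beta)$, there is a decision tree of depth at most $e^L$ such that
$$\Pr_{x\sim\nu}\big[\|q\|_{2,\mathrm{leaf}(x)}>e^L|q(x)|\big]\le\beta .$$

*Proof.* Put $\tau=\beta(\beta/\ell)^{8\ell}$. Call a polynomial $f$ of degree at most $\ell$ *flat* if all its influences are at most $\tau\|f\|_2^2$. A flat $f$ satisfies $\nu(|f|<\tau\|f\|_2)=O(\beta)$. This follows from Chebyshev's inequality if $\mathrm{Var}f\le\beta\|f\|_2^2$, and from (4) otherwise. So it suffices to make $q$ flat at a random leaf with probability $1-\beta$.

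Suppose the current restriction $f$ is not flat, and normalize it so that $\|f\|_2=1$. Query all variables of influence greater than $\tau'=\tau^281^{-\ell}/(32\ell)$. There are at most $\ell/\tau'$ of them. Let $f'$ be the resulting random restriction. Applying (1) with $a=4$ to the discrete derivatives of $f$ gives
$$\mathbb E\sum_i(\mathrm{Inf}_if')^2\le9^\ell\sum_{i\text{ unqueried}}(\mathrm{Inf}_if)^2\le9^\ell\ell\tau' .$$
So some influence of $f'$ exceeds $\tau/2$ with probability at most $9^{-\ell}/8$.

Also $\mathbb E\|f'\|_2^2=1$ and $\mathbb E\|f'\|_2^4\le9^\ell$. By the Paley–Zygmund inequality, $\|f'\|_2^2\ge1/2$ with probability at least $9^{-\ell}/4$. Thus $f'$ is flat with probability at least $9^{-\ell}/8$. Repeat for at most $\lceil8\cdot9^\ell\ln(1/\beta)\rceil$ rounds, stopping at flat restrictions. ∎

**Proposition 12.** Let $0<\beta\le1/2$. There are a number $1\le L\le\mathrm{poly}(d/\beta)$ and decision trees $\mathcal T_J$, one for each $J\subseteq[n]$, with the following properties. The tree $\mathcal T_J$ has depth at most $e^L$ and queries no variable in $J$. Let $R_J(x)$ be the $L^2$ norm of $p$ on the leaf of $\mathcal T_J$ containing $x$. For every $0\le\lambda\le c_0\beta^3/d^5$, where $c_0>0$ is absolute, a uniform $x$ and an independent $\lambda$-random $J$ satisfy
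$$\Pr\big[\,|\ln R_J(x)-\ln|p(x)||>L\,\big]\le\beta .$$

*Proof.* Apply Lemma 11 to $N_J^2$, which is a polynomial of degree at most $2d$ in the variables outside $J$. We have $R_J(x)^2\le\|N_J^2\|_{2,\mathrm{leaf}(x)}$. Lemmas 10 and 11 then give $R_J(x)\le e^L|p(x)|$ with probability $1-O(\beta)$. Markov's inequality on each leaf gives $|p(x)|\le\beta^{-1/2}R_J(x)$ with probability at least $1-\beta$. ∎

## 5. Families of subcubes at a single scale

Fix $0<\varepsilon\le1/4$. For the rest of the paper, set
$$\beta=\frac\varepsilon{d+2},\qquad\lambda=\frac{c_0\beta^3}{d^5(d+2)},\qquad\gamma=\frac1{4(d+2)} .$$
Take $L$, $\mathcal T_J$ and $R_J$ from Proposition 12, and put $L'=L/\beta$.

A *chain* of length $j\ge0$ is a tuple $\mathbf I=(I_1,\dots,I_j)$ of disjoint subsets of $[n]$. Write $J(\mathbf I)$ for their union. A *random extension* $\mathbf II$ appends a $\lambda$-random subset $I$ of $[n]\setminus J(\mathbf I)$.

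A *$j$-face* is a pair $(\mathbf I,x)$, where $\mathbf I$ has length $j$ and the coordinates of $x$ in $J(\mathbf I)$ are ignored. In particular, $0$-faces are points.

Start from a uniform point and extend the empty chain $d+2$ times. This gives random faces $F_0,\dots,F_{d+2}$, with the following conditional laws.

- Given $F_j=(\mathbf I,x)$, the face $F_{j+1}$ is $(\mathbf II,x)$ for a random extension. Call this an *up-move*.
- Given $F_{j+1}=(\mathbf II,x)$, the face $F_j$ is $(\mathbf I,x^\omega)$ for a uniform subset $\omega\subseteq I$. Call this a *down-move*.

For $\zeta\in[0,L']$, define the *scale* of $(\mathbf I,x)$ to be the least element of $\{e^{\zeta+sL'}:s\in\mathbb Z\}$ that is at least $R_{J(\mathbf I)}(x)$.

**Lemma 13.** There are a choice of $\zeta$ and a family of *good* faces with the following properties.

(a) From a good face, an up-move (if $j\le d+1$) and a down-move (if $j\ge1$) each reach a good face of the same scale with probability at least $\gamma$.

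(b) All but a $9\varepsilon$ fraction of points $x$ are good and have a scale $\theta$ with $|p(x)|\ge e^{-2L'}\theta$.

(c) The set $\Theta$ of scales of good points has size at most $\Lambda=\gamma^{-4/\lambda}$.

*Proof.* Let $\beta_j$ be the probability that $F_j$ and $F_{j+1}$ have different scales. By Proposition 12, their values of $\ln R$ differ by at most $2L$, except with probability $2\beta$. So the average of $\beta_j$ over $\zeta$ is at most $4\beta$. Fix $\zeta$ with $\sum_j\beta_j\le4\varepsilon$.

Starting from all faces, repeatedly delete one face that violates (a), recording whether it was deleted for its up-move or its down-move. Call the remaining faces good. Then (a) holds.

Let $a_j$ and $b_j$ be the probabilities that $F_j$ is deleted for the two respective reasons. Note that $a_{d+2}=b_0=0$. We claim that
$$(1-\gamma)a_j\le\beta_j+a_{j+1}+\gamma b_{j+1},\qquad(1-\gamma)b_{j+1}\le\beta_j+b_j+\gamma a_j .$$
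Suppose $F_j$ is deleted for its up-move. With conditional probability at least $1-\gamma$, the face $F_{j+1}$ has a different scale or was deleted earlier. If $F_{j+1}$ has the same scale and was deleted earlier for its down-move, then $F_j$ was one of its surviving neighbours at that time. This last case has total probability at most $\gamma b_{j+1}$. That proves the first inequality, and the second is symmetric.

Let $r$ be the largest of all the $a_j$ and $b_j$. Telescoping gives $r\le4\varepsilon+2\gamma(d+2)r$, so $r\le8\varepsilon$. Proposition 12 with $\lambda=0$ now gives (b).

For (c), let $A\neq\emptyset$ be the set of good points of one scale. An up-move followed by a down-move resamples a $\lambda$-random set of coordinates. By (a) and (3), $\gamma^2\nu(A)\le\nu(A)^{2/(2-\lambda)}$. Hence $\nu(A)\ge\gamma^{4/\lambda}$. The sets $A$ for different scales are disjoint. ∎

## 6. Replacing $p$ at one scale

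Fix $\theta\in\Theta$. In this section we divide $p$ and all scales by $\theta$, so that $\theta=1$. Let $g_{\mathbf I}(x)$ be the indicator that $(\mathbf I,x)$ is good and has scale $1$. For chains of length at most $d+1$, define
$$u_{\mathbf I}=\mathbb E_I\,g_{\mathbf II},\qquad v_{\mathbf I}=p\,u_{\mathbf I}.$$
The function $g_{\mathbf I}$ is supported on leaves of $\mathcal T_{J(\mathbf I)}$ on which $p$ has norm at most $1$. So $\|pg_{\mathbf I}\|_2\le1$, and both $u_{\mathbf I}$ and $v_{\mathbf I}$ have norm at most $1$.

Let $m\ge Cd/\varepsilon$ be an integer, to be chosen in Section 7. Put $k_0=\lceil Cm/\lambda\rceil$ and define
$$U_{\mathbf I}=u_{\mathbf I}^{\le k_0},\qquad V_{\mathbf I}=v_{\mathbf I}^{\le k_0}.$$
The polynomial $U_{\mathbf I}$ does not depend on the variables in $J(\mathbf I)$, and $V_{\mathbf I}$ has degree at most $d$ in them. Moreover,
$$\|U_{\mathbf I}-u_{\mathbf I}\|_2\le e^{-m},\qquad\|V_{\mathbf I}-v_{\mathbf I}\|_2\le e^{-m}. \tag{7}$$
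Indeed, $\widehat{pg_{\mathbf II}}(S)=0$ unless $|S\cap J(\mathbf II)|\le d$. For $|S|>k_0$, the Chernoff bound shows that this condition has probability at most $e^{-2m}$ over $I$. Cauchy–Schwarz gives $\hat v_{\mathbf I}(S)^2\le e^{-2m}\,\mathbb E_I\widehat{pg_{\mathbf II}}(S)^2$, and we sum over $S$. The same argument applies to $u_{\mathbf I}$.

Put $\alpha=\gamma^5/30$. Call $x$ *$\mathbf I$-active* if $|U_{\mathbf I}(x)|\ge\alpha$. At such points, define the error
$$\mathcal E_{\mathbf I}=V_{\mathbf I}/U_{\mathbf I}-p .$$
We want to show that $\mathcal E_\emptyset$ is tiny at most active points under any $k$-wise independent distribution. Proposition 7 does not apply directly to $V_\emptyset-U_\emptyset p$, because we have no bound on $\|p\|_2$. We will compare the error at $x$ with the error at the end of a random walk from $x$.

An *$\mathbf I$-step* from $x$ chooses a random extension $\mathbf II$ and a uniform subset $\omega\subseteq I$, and moves to $x^\omega$. It *succeeds* if $x$ is $\mathbf II$-active and $x^\omega$ is $\mathbf I$-active. The *$\mathbf I$-walk* $x_0,\dots,x_t$ takes
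$$t=\lceil(L+1)/\lambda\rceil$$
independent $\mathbf I$-steps, whether or not they succeed. If $x_0$ is $k$-wise independent, then so is each $x_i$. Note that $t$ and $\alpha$ do not depend on $m$.

Call a quantity *negligible* if it is $O(e^{-cm})$. Since $1/\alpha$ and $1/\lambda$ are at most $\mathrm{poly}(m)$, multiplying by fixed powers of them preserves negligibility.

**Lemma 14.** There are $k=\mathrm{poly}(m)$ and a negligible $\delta$ such that the following holds. Let $\mathbf I$ be a chain of length at most $d$, and let $x$ have a $k$-wise independent distribution $\mu$. Then each of these events has probability at most $\delta$.

(i) For any fixed extension $\mathbf II$: the point $x$ is active for both $\mathbf I$ and $\mathbf II$, and $|\mathcal E_{\mathbf I}(x)-\mathcal E_{\mathbf II}(x)|>\delta$.

(ii) The point $x$ is $\mathbf I$-active, and an $\mathbf I$-step from $x$ succeeds with probability less than $\alpha^4$.

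(iii) The endpoint $x_t$ of the $\mathbf I$-walk from $x$ is $\mathbf I$-active, and $|\mathcal E_{\mathbf I}(x_t)|>\delta$.

*Proof.* Call a polynomial *tame* if its degree and the logarithm of its norm are at most $\mathrm{poly}(m)$. By (2), a product of boundedly many tame polynomials is tame.

Suppose that $Q$ is tame, $[a,b]\subseteq[-3,3]$, $b-a\ge e^{-m}$ and $\eta\ge(b-a)/\mathrm{poly}(m)$. After an affine change, Proposition 7 gives
$$\mu(Q\notin[a-\eta,b+\eta])\le16\,\nu(Q\notin[a,b])+e^{-m}. \tag{8}$$
This inequality can be averaged over a random choice of $Q$. Only finitely many polynomial bounds occur below, so one choice of $k=\mathrm{poly}(m)$ serves for all of them. Write $J,u,v,U,V$ for the objects attached to $\mathbf I$.

**(i)** The polynomial $Q=VU_{\mathbf II}-V_{\mathbf II}U$ is tame. Since $vu_{\mathbf II}-v_{\mathbf II}u=0$, (7) gives $\|Q\|_1\le4e^{-m}$. By Markov's inequality and (8), $|Q|\le2e^{-m/2}$ outside a set of negligible $\mu$-measure. At points active for both chains, $|\mathcal E_{\mathbf I}-\mathcal E_{\mathbf II}|\le|Q|/\alpha^2$.

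**(ii)** Fix any $x$. By Lemma 13(a), with probability at least $\gamma u(x)$ a step $(I,\omega)$ has $g_{\mathbf II}(x)=g_{\mathbf I}(x^\omega)=1$. In that case, again by Lemma 13(a), both $u_{\mathbf II}(x)$ and $u(x^\omega)$ are at least $\gamma$. Hence
$$\mathbb E_{I,\omega}\big[u_{\mathbf II}(x)^4\,u(x^\omega)^4\big]\ge\gamma^9u(x)\ge\gamma^9u(x)^2. \tag{9}$$

Sample $s=\lceil m\alpha^{-8}\rceil$ independent steps $(I^{(i)},\omega^{(i)})$. Define the tame polynomials
$$A_i(x)=U_{\mathbf II^{(i)}}(x),\qquad B_i(x)=U(x^{\omega^{(i)}}),\qquad Q=\frac1s\sum_{i=1}^sA_i^4B_i^4-\gamma^9U^2 .$$
First let $x$ be uniform. By (9), Hoeffding's inequality and (7), we have $Q\in[-\alpha^4,2]$ and all $|A_i|,|B_i|\le3/2$, except with negligible probability over $x$ and the sample. By (8), when $x\sim\mu$ we have
$$Q\ge-2\alpha^4\quad\text{and}\quad|A_i|,|B_i|\le2\ \text{ for all }i, \tag{10}$$
except with negligible probability.

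Suppose that (10) holds and $x$ is $\mathbf I$-active. Since $\gamma^9\ge900\alpha^2$, the average of the terms $A_i^4B_i^4$ is at least $898\alpha^4$. A failed step contributes at most $16\alpha^4$, and a successful step contributes at most $256$. So at least a $3\alpha^4$ fraction of the sampled steps succeed.

If the true success probability at $x$ is below $\alpha^4$, Markov's inequality shows that such a sample has probability at most $1/3$. So (10) fails with probability at least $2/3$ at every point of event (ii). That event therefore has negligible measure.

**(iii)** Let $K$ be the set of coordinates outside $J$ that lie in none of the $t$ sets $I$ chosen by the walk. It is a $\rho$-random subset of $[n]\setminus J$, where $\rho=(1-\lambda)^t\le e^{-L-1}$.

Given $K$, the coordinates $y$ of $x_t$ outside $J\cup K$ are uniform and independent of $x$. Conditionally on $(K,y)$, the point $x_t$ is thus $k$-wise independent on a subcube $F$ with free coordinates $J\cup K$. Let $z$ be uniform on $F$. Unconditionally, $z$ is uniform on the cube and independent of $K$.

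For an extension $\mathbf II$, let $w_I$ be the indicator of the union of those leaves of $\mathcal T_{J\cup I}$ that satisfy two conditions:

- $p$ has norm at most $1$ on the leaf;
- the path to the leaf queries at most $m$ variables of $K$.

Put $w=\mathbb E_Iw_I$, where $I$ is a fresh random extension. Then $0\le w\le1$ and $\|wp\|_2\le1$. The restriction of $w$ to $F$ has degree at most $m$.

A fixed path contains more than $m$ variables of $K$ with probability at most $(e^L\rho)^m\le e^{-m}$. Hence $\mathbb E\max(u(z)-w(z),0)\le e^{-m}$. Also, by (7),
$$\|w(V-Up)\|_1\le\|V-v\|_2+\|U-u\|_2\|wp\|_2\le2e^{-m}.$$
By Markov's inequality and (7), the following hold at $z$ except with negligible probability:
$$w\pm U\in[-\alpha/4,\,3],\qquad|w(V-Up)|\le e^{-m/2}.$$

Outside a negligible set of $(K,y)$, the functions $U$, $V$ and $wp$ all have norm at most $e^m$ on $F$. In that case $w\pm U$ and $wV-U\cdot wp$ are tame on $F$. Apply (8) on $F$ and average over $(K,y)$. Except with negligible probability, the point $x_t$ satisfies
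$$w\ge|U|-\alpha/2,\qquad|w(V-Up)|\le2e^{-m/2}.$$
If $x_t$ is also $\mathbf I$-active, then $w(x_t)\ge\alpha/2$, and so $|\mathcal E_{\mathbf I}(x_t)|\le4e^{-m/2}/\alpha^2$. ∎

**Proposition 15.** With $k$ as in Lemma 14, there is $\delta_0\le\exp(\mathrm{poly}(d/\varepsilon)-cm)$ such that every $k$-wise independent $\mu$ satisfies
$$\mu\big(|U_\emptyset|\ge\alpha\ \text{ and }\ |V_\emptyset/U_\emptyset-p|>\delta_0\big)\le\delta_0 .$$

*Proof.* Write $\Delta_\omega f(x)=f(x)-f(x^\omega)$. Put $\Gamma=2^{d+3}t\alpha^{-4t}$ and $\delta_j=\Gamma^{d+1-j}\delta$. Then $\delta_0$ satisfies the stated bound. We prove the following claim by downward induction on $j$. The case $j=0$ is the proposition.

*Claim.* Let $\mathbf I=(I_1,\dots,I_j)$ be a chain, let $\omega_i\subseteq I_i$, and put $\Delta=\Delta_{\omega_1}\cdots\Delta_{\omega_j}$. Under every $k$-wise independent $\mu$, the set
$$\mathcal B=\{x:\ x\text{ is }\mathbf I\text{-active and }|\Delta\mathcal E_{\mathbf I}(x)|>\delta_j\}$$
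has measure at most $\delta_j$.

The expression $\Delta\mathcal E_{\mathbf I}(x)$ is defined at active points, because activity is invariant under flips in $J(\mathbf I)$.

Let $j=d+1$. The sets $\omega_i$ are disjoint, so $\Delta$ annihilates every polynomial of degree at most $d$ in the variables of $J(\mathbf I)$. With the other variables fixed, $\mathcal E_{\mathbf I}$ is such a polynomial. Thus $\mathcal B$ is empty.

Now let $j\le d$, and run the $\mathbf I$-walk from $x_0\sim\mu$. Let $\mathcal S_i$ be the event that $x_0\in\mathcal B$ and the first $i$ steps succeed. On $\mathcal S_i$, the point $x_i$ is $\mathbf I$-active. Lemma 14(ii), applied to the unconditional law of $x_i$, gives $\Pr[\mathcal S_{i+1}]\ge\alpha^4(\Pr[\mathcal S_i]-\delta)$. Therefore
$$\Pr[\mathcal S_t]\ge\alpha^{4t}\mu(\mathcal B)-t\delta. \tag{11}$$

Consider a successful step $(I,\omega)$ from an active point $x_i$. We have
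$$\Delta\mathcal E_{\mathbf I}(x_i)-\Delta\mathcal E_{\mathbf I}(x_{i+1})=\Delta\Delta_\omega\mathcal E_{\mathbf II}(x_i)+\Delta\Delta_\omega(\mathcal E_{\mathbf I}-\mathcal E_{\mathbf II})(x_i).$$
All $2^{j+1}$ points involved are active for both $\mathbf I$ and $\mathbf II$. Given only $(I,\omega)$, each of these points has a $k$-wise independent law. Apply the induction hypothesis to the first term on the right, and Lemma 14(i) to each point in the second. The probability that $x_i$ is active, the step succeeds, and the left side exceeds $\delta_{j+1}+2^{j+1}\delta$ in absolute value is at most $\delta_{j+1}+2^{j+1}\delta$.

Next, $\Delta\mathcal E_{\mathbf I}(x_t)$ involves $2^j$ fixed flips of $x_t$. Each is the endpoint of an $\mathbf I$-walk from a $k$-wise independent point. By Lemma 14(iii), the probability that $x_t$ is active and $|\Delta\mathcal E_{\mathbf I}(x_t)|>2^j\delta$ is at most $2^j\delta$.

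Put
$$\delta'=t(\delta_{j+1}+2^{j+1}\delta)+2^j\delta\le2^{d+2}t\,\delta_{j+1}.$$
The exceptional events above have total probability at most $\delta'$. If $\mathcal S_t$ occurs and none of them does, then telescoping gives $|\Delta\mathcal E_{\mathbf I}(x_0)|\le\delta'\le\delta_j$. This contradicts $x_0\in\mathcal B$. Hence $\Pr[\mathcal S_t]\le\delta'$, and (11) gives
$$\mu(\mathcal B)\le\alpha^{-4t}(\delta'+t\delta)\le\Gamma\delta_{j+1}=\delta_j .\qquad∎$$

## 7. Proof of the main results

**Proof of Theorem 1.** Return to the original normalization of $p$. For each $\theta\in\Theta$, let $u_\theta,U_\theta,V_\theta$ be the functions that Section 6 attaches to the empty chain at scale $\theta$. Put
$$B=\sqrt{\Lambda/\varepsilon},\qquad T=\Lambda B^2 .$$
Let $a$ be the least positive integer with $4^a\alpha^2e^{-2L'}\ge3T$. Both $a$ and $\ln\Lambda$ are at most $\mathrm{poly}(d/\varepsilon)$, and neither depends on $m$. We can therefore choose $m=\mathrm{poly}(d/\varepsilon)$ so that
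$$\delta_0\le\min\{(\alpha/B)^{2a},\ \varepsilon/\Lambda\},\qquad4\Lambda e^{-2m}\le\varepsilon\gamma^2 .$$
Define
$$P=\sum_{\theta\in\Theta}(U_\theta/\alpha)^{2a}\,U_\theta V_\theta .$$
By (2), the degree of $P$ and the logarithm of its norm are at most $\mathrm{poly}(d/\varepsilon)$. Take $k=\mathrm{poly}(d/\varepsilon)$ large enough for Proposition 15, and for Proposition 8 applied to $P/T-1$. Every $k$-wise independent $\mu$ then satisfies
$$\mu(P>T)\ge\nu(P\ge2T)-\varepsilon. \tag{12}$$

Let $\mathcal G$ be the event that, for every $\theta\in\Theta$:

- $|U_\theta|\le B$ and $|V_\theta|\le B$;
- either $|U_\theta|<\alpha$ or $|V_\theta/U_\theta-p/\theta|\le\delta_0$.

By Markov's inequality for $U_\theta^2$ and $V_\theta^2$, and by Proposition 15, the event $\mathcal G$ has probability at least $1-3\varepsilon$ under both $\mu$ and $\nu$.

On $\mathcal G$, a term of $P$ with $|U_\theta|<\alpha$ has absolute value at most $B^2$. Every other term is within $B^2$ of $(U_\theta/\alpha)^{2a}U_\theta^2\,p/\theta$. So on $\mathcal G$ we have
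$$|P-Zp|\le T,\qquad\text{where }Z=\sum_{\theta:\,|U_\theta|\ge\alpha}\frac{(U_\theta/\alpha)^{2a}U_\theta^2}\theta\ \ge0. \tag{13}$$
In particular, $P>T$ implies $p>0$ on $\mathcal G$. Hence
$$\mu(p>0)\ge\mu(P>T)-3\varepsilon. \tag{14}$$

Now let $x$ be uniform. By Lemma 13(a,b), with probability at least $1-9\varepsilon$ there is a $\theta\in\Theta$ with $u_\theta(x)\ge\gamma$ and $|p(x)|\ge e^{-2L'}\theta$. By (7), with probability at least $1-\varepsilon$ we have $|U_\theta(x)-u_\theta(x)|\le\gamma/2$ for all $\theta$. When both events hold, $U_\theta(x)\ge2\alpha$, and so
$$Z(x)|p(x)|\ge4^a\alpha^2e^{-2L'}\ge3T .$$
If in addition $x\in\mathcal G$ and $p(x)>0$, then (13) gives $P(x)\ge2T$. Thus
$$\nu(P\ge2T)\ge\nu(p>0)-13\varepsilon. \tag{15}$$

Combining (12), (14) and (15) gives $\mu(p>0)\ge\nu(p>0)-17\varepsilon$. Since $p$ has no zeros, the same argument for $-p$ gives the opposite inequality. Replacing $\varepsilon$ by $\varepsilon/17$ completes the proof. ∎

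**Proof of Corollary 3.** Part 1 follows because $k$-wise independent bits can be generated explicitly from $O(k\log n)$ random bits [ABI].

Part 2 follows from linear programming duality [Ba]. If all $k$-wise independent distributions $\varepsilon$-fool $f$, then there are degree-$k$ polynomials $f_-\le f\le f_+$ with $\mathbb E_\nu(f_+-f_-)\le2\varepsilon$.

For part 3 we use the following result of [ABFR]. Given any input distribution, an $\mathsf{AC}^0$ circuit of size $S$ and depth $h$ agrees, with probability at least $1-\eta$, with a real polynomial of degree $O(\log(S/\eta))^{2h}$. Apply this to each input of the threshold gate, with distribution $(\mu+\nu)/2$ and $\eta=\varepsilon/S$. Under both $\mu$ and $\nu$, the whole circuit then agrees with a single PTF of degree $(\log(S/\varepsilon))^{O(h)}$, except with probability $2\varepsilon$. Apply Theorem 1 to that PTF. ∎
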